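\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bV}{{\bf V}}
\newcommand{\bL}{{\bf L}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\rest}{{\restriction}}
\newcommand{\acc}{{\rm acc}}
\newcommand{\fil}{{\rm fil}}
\newcommand{\pos}{{\rm pos}}
\newcommand{\sep}{{\rm sep}}
\newcommand{\name}[1]{\underset{\sim}{#1}}

\begin{document}

\title{There may be no P--points on $\omega_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A uniform ultrafilter on a regular cardinal $\lambda$ is a P--point if every function from $\lambda$ to $\lambda$ is bounded or $({<}\lambda)$--to--one on a set from the ultrafilter. We show that for every regular uncountable $\lambda$ there is a cofinality preserving extension of $\bL$ with no P--points on $\lambda$. In particular, the Rudin--Keisler order of uniform ultrafilters on $\omega_1$ may have no minimal elements. This is consistent both with CH and with ${\rm MA}+\neg{\rm CH}$, and no large cardinals are needed.
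\end{abstract}

\maketitle

\section{Introduction}

Shelah \cite{Sh830} proposed to carry the theory of P--points from $\omega$ to regular uncountable cardinals $\lambda$ which need not be measurable. One of the results he listed for generalization is his theorem that there may be no P--points on $\omega$ (see \cite{Wi82}, \cite[Ch.~VI]{Shf}). His candidate for the right notion was that of a {\em very reasonable ultrafilter}. For inaccessible $\lambda$, Ros{\l}anowski and Shelah \cite{RS890} built a model in which some very reasonable ultrafilter has a small generating system, and a model in which none does. They asked if very reasonable ultrafilters may be missing altogether, and if inaccessibility is needed.

Very reasonability is a demanding property, and it is only one way of reading the words ``P--point on $\lambda$''. Here we deal with the literal reading. A uniform ultrafilter $D$ on $\lambda$ is a {\em P--point\/} if every $f:\lambda\longrightarrow\lambda$ is bounded or $({<}\lambda)$--to--one on a set from $D$ (compare Blass \cite{Bl70} and Kanamori \cite{Ka76}). This class contains the weakly normal ultrafilters and the very reasonable ones. It also contains the {\em uniformly selective\/} ultrafilters, that is, the Rudin--Keisler minimal uniform ultrafilters on $\lambda$. These exist whenever $2^\lambda=\lambda^+$ (see \cite{Bl70}, \cite{CN74}). Benhamou, Moore and Serafin \cite{BMS} recently showed that under PFA the ultrafilter on $\omega_1$ derived from a coherent Aronszajn tree is of this kind. We know of no earlier model in which a regular uncountable cardinal carries no uniformly selective ultrafilter. We remove the entire class of P--points.

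\begin{theorem}\label{main}
Assume $\bV=\bL$ and let $\lambda$ be a regular uncountable cardinal. There is a forcing notion which preserves cofinalities, adds no sequences of ordinals of length ${<}\lambda$, and forces
\[\mbox{`` $2^\lambda=\lambda^{++}$ and there is no P--point on $\lambda$ ''.}\]
There are no P--points on $\lambda$ in any further $\lambda$--cc extension either.
\end{theorem}

Two difficulties separate this from the countable case. First, the usual arguments on $\omega$ take a sequence of sets from the ultrafilter, make it decreasing, and pass to a pseudo-intersection. A countably incomplete ultrafilter on $\lambda$ does not allow this for sequences of length $\lambda$, and P--points on $\lambda$ turn out to be rather resilient (Proposition \ref{robust}). So we add $\lambda^+$ functions which cannot all be bounded modulo an ultrafilter, and we arrange that none of them is $({<}\lambda)$--to--one on a large set. They are read from a generic sequence of words in a free group. Second, every new club of $\lambda$ has to contain an old one. At a successor cardinal $\lambda=\lambda^{<\lambda}$ this rules out $({<}\lambda)$--complete forcing, since a new subset of $\lambda$ would give a new branch of an old $\lambda$--tree. We replace completeness by condensation.

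Our forcing is a noncommutative relative of the forcing $\bbP^*$ of \cite{RS890}, which goes back to Goldstern and Shelah \cite{GS90}. The use of many generic objects side by side, with the ultrafilter choosing between two translates of a condition, comes from Chodounsk\'y and Guzm\'an \cite{CG19} (for a recent proof on $\omega$ see also \cite{CGV}). The fusion follows the pattern of Kanamori \cite{Ka80}. The condensation argument is modelled on Jensen's proofs of $\diamondsuit^+$ (see \cite{De84}) and of distributivity in \cite{BJW}. Lemma \ref{separ} is in the spirit of Benda and Ketonen \cite{BK74}.

In the second section we compare P--points with reasonable ultrafilters. The third section isolates the property of $\bL$ which substitutes for inaccessibility. The forcing notion is defined in the fourth section, and in the fifth we prove its preservation properties. In the last section we show that it leaves no P--points.
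\medskip

\noindent{\bf Notation:}\quad In forcing, {\em $p\leq q$ means that $q$ is stronger than $p$}. Names carry a tilde below.
\begin{enumerate}
\item $\lambda$ is a regular uncountable cardinal and $\chi=\lambda^{+++}$.
\item A {\em club\/} is a closed unbounded subset of $\lambda$ {\em containing $0$}. For a club $C$ and $\alpha<\lambda$ we put $h_C(\alpha)=\max(C\cap(\alpha+1))$. The set of non-zero limit points of $C$ is $\acc(C)$.
\item For $f,g\in{}^\lambda\lambda$ we write $\{f<g\}$ for $\{\alpha<\lambda:f(\alpha)<g(\alpha)\}$, and similarly for other relations.
\item For sequences $s,s'$ of zeros and ones, $\Delta(s,s')$ is the length of their longest common initial segment.
\item ${\rm ZFC}^-$ is ZFC without the power set axiom, with collection. For $N\prec(\cH(\chi),\in)$, the transitive collapsing map of $N$ is $k_N$.
\end{enumerate}

\section{Reasonable and less reasonable P--points}

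For $f\in{}^\lambda\lambda$, $\xi<\lambda$ and a club $C$ let
\[B(f,\xi,C)=\{f\leq\xi\}\cup\{f\geq h_C\}.\]
This set grows when $\xi$ increases or $C$ shrinks.

\begin{observation}\label{basic}
A function $f\in{}^\lambda\lambda$ is $({<}\lambda)$--to--one on $A$ if and only if $A\subseteq\{f\geq h_C\}$ for some club $C$. Hence a uniform ultrafilter is a P--point if and only if for every $f$ it contains some $B(f,\xi,C)$.
\end{observation}

\begin{proof}
For the non-trivial direction, let $C$ consist of those $\delta$ for which $A\cap\{f<\delta\}\subseteq\delta$.
\end{proof}

\begin{definition}\label{notions}
Let $D$ be a uniform ultrafilter on $\lambda$.
\begin{enumerate}
\item $D$ is {\em weakly normal\/} if every regressive function is bounded on a set from $D$.
\item $D$ is {\em weakly reasonable\/} if for every club $C$ there is a club $C'\subseteq C$ with $\{h_{C'}<h_C\}\in D$. (This is the form given in \cite[Obs.~1.5(B)]{Sh830}.)
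\item (\cite[Def.~2.5]{Sh830}, \cite{RS890}) A member $p$ of ${\mathbb Q}^0_\lambda$ consists of a closed unbounded set $C^p$ of limit ordinals and non-principal ultrafilters $d^p_\gamma$ on the intervals $Z^p_\gamma=[\gamma,\min(C^p\setminus(\gamma+1)))$, for $\gamma\in C^p$. The filter $\fil(p)$ consists of the sets $A$ such that $A\cap Z^p_\gamma\in d^p_\gamma$ for all large $\gamma\in C^p$. The ultrafilter $D$ is {\em very reasonable\/} if it is weakly reasonable and it is the union of a $({<}\lambda^+)$--directed family of filters $\fil(p)$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{compare}
\begin{enumerate}
\item Every very reasonable ultrafilter is a P--point.
\item If some P--point on $\lambda$ is not weakly reasonable, then $\lambda$ carries a weakly normal ultrafilter.
\end{enumerate}
\end{proposition}

\begin{proof}
(1)\quad Let $D$ be very reasonable and suppose $\{f>\xi\}\in D$ for all $\xi<\lambda$. All these sets belong to one filter $\fil(p)\subseteq D$. Choose $\varepsilon_\xi$ so that $\{f>\xi\}\cap Z^p_\gamma\in d^p_\gamma$ for $\gamma\in C^p\setminus\varepsilon_\xi$. Let $C\subseteq C^p\cup\{0\}$ be a club of ordinals closed under $\xi\mapsto\varepsilon_\xi$, and let $C'\subseteq C$ be a club with $W=\{h_{C'}<h_C\}\in D$. The set $W$ is a union of intervals $Z^p_\gamma$. On such an interval $h_{C'}$ has a constant value $\xi$, and $\varepsilon_\xi<h_C(\gamma)\leq\gamma$. Therefore $(\lambda\setminus W)\cup\{f>h_{C'}\}\in\fil(p)$, and so $\{f>h_{C'}\}\in D$.

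(2)\quad Let $D$ be a P--point and let $C$ be a club such that $\{h_{C'}=h_C\}\in D$ for all clubs $C'\subseteq C$. If $g$ is regressive, then $\{g\circ h_C\geq h_{C'}\}\notin D$ for all these $C'$. So $g\circ h_C$ is bounded on a set from $D$. Thus the image of $D$ under $h_C$ is weakly normal.
\end{proof}

A uniformly selective ultrafilter makes every function bounded or one-to-one, so it includes no filter $\fil(p)$. Thus the converse of \ref{compare}(1) fails whenever $2^\lambda=\lambda^+$.

Call a filter $F$ on $\lambda$ a {\em P--filter\/} if it contains the co-bounded sets, and every $f$ satisfying $\{f>\xi\}\in F$ for all $\xi<\lambda$ is $({<}\lambda)$--to--one on a set from $F$. The second part of the next proposition is not used later, but it indicates why we work with $\lambda^+$ functions rather than $\lambda$.

\begin{proposition}\label{robust}
\begin{enumerate}
\item If there is a P--point on $\lambda$ in some $\lambda$--cc extension of $\bV$, then there is one in $\bV$.
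\item If $F$ is a P--filter and ${\mathcal P}(\lambda)/F$ has a dense subset of size at most $\lambda$, then $F$ extends to a P--point.
\end{enumerate}
\end{proposition}

\begin{proof}
(1)\quad Suppose that a complete $\lambda$--cc Boolean algebra $\mathbb B$ forces $\name{D}$ to be a P--point. In $\bV$, take any ultrafilter $u$ on $\mathbb B$, and let $D'$ consist of those $A\subseteq\lambda$ for which the Boolean value of ``$A\in\name{D}$'' is in $u$. This is a uniform ultrafilter. Let $f\in{}^\lambda\lambda$. Every club of the extension contains a club from $\bV$. So there is a maximal antichain, each member of which forces $B(f,\xi,C)\in\name{D}$ for some $\xi,C\in\bV$. Taking the supremum of these $\xi$ and the intersection of these $C$, we get a single set $B(f,\xi,C)$ which is forced to be in $\name{D}$. It belongs to $D'$.

(2)\quad Let $P$ be a family of at most $\lambda$ many $F$--positive sets which is dense under inclusion modulo $F$. Write it as a continuous increasing union of non-empty sets $P_\delta$ ($\delta<\lambda$) of size ${<}\lambda$. For $f\in{}^\lambda\lambda$ let $O_f$ consist of the members of $P$ included modulo $F$ in some $B(f,\xi,C)$.

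The set $O_f$ is dense. Indeed, let $A\in P$. If some $A\cap\{f\leq\xi\}$ is positive, pass to a member of $P$ below it. Otherwise apply the P--filter property to the function which is $f$ on $A$ and the identity elsewhere, and conclude that $A\in O_f$.

Choose $\delta_f$ such that $O_f\cap P_{\delta_f}$ is dense in $P_{\delta_f}$. Then choose one set $B_f=B(f,\xi,C)$ which includes, modulo $F$, every member of $O_f\cap P_{\delta_f}$. If $\delta_{f_0}\leq\ldots\leq\delta_{f_n}$, we may successively pick sets $A_m\in O_{f_m}\cap P_{\delta_{f_m}}$ which decrease modulo $F$. Hence $B_{f_0}\cap\ldots\cap B_{f_n}$ is positive. Any ultrafilter extending $F$ and containing all $B_f$ is a P--point.
\end{proof}

\begin{lemma}\label{separ}
Assume $\lambda^{<\lambda}=\lambda$, and let $D$ be an ultrafilter on $\lambda$. Suppose that $x_i\in{}^\lambda 2$ are distinct, $\varphi_i\in{}^\lambda\lambda$ (for $i<\lambda^+$), and
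\[\{\max(\varphi_i,\varphi_j)>\Delta(x_i,x_j)\}\in D\quad\mbox{ whenever }i\neq j.\]
Then some $\varphi_i$ is bounded on no set from $D$.
\end{lemma}

\begin{proof}
Otherwise pick $\xi_i<\lambda$ with $\{\varphi_i\leq\xi_i\}\in D$. There are $i\neq j$ such that $\xi_i=\xi_j=\xi$ and $x_i\rest\xi=x_j\rest\xi$. Then $\max(\varphi_i,\varphi_j)\leq\xi\leq\Delta(x_i,x_j)$ on a set from $D$, a contradiction.
\end{proof}

\section{Doing without an inaccessible}

\begin{definition}\label{capt}
A sequence $\langle M_\delta:\delta<\lambda\rangle$ is {\em capturing\/} if the following hold.
\begin{enumerate}
\item[(a)] Each $M_\delta$ is a transitive model of ${\rm ZFC}^-$ of size ${<}\lambda$, $\delta\in M_\delta$, and $M_\gamma\subseteq M_\delta$ for $\gamma<\delta$.
\item[(b)] Let $S$ be a function from the set of all sequences of clubs of length ${<}\lambda$ into $\cH(\chi)$. Then there is a $\subseteq$--decreasing sequence of clubs $\bar{E}=\langle E_\zeta:\zeta<\lambda\rangle$ with the following property, where $y_\zeta=S(\bar{E}\rest\zeta)$. Whenever $0<\xi<\lambda$ and $0<\delta\in\bigcap_{\zeta<\xi}E_\zeta$, there is $N\prec(\cH(\chi),\in)$ such that $N\cap\lambda=\delta$, $\{\lambda\}\cup\{y_\zeta:\zeta<\xi\}\subseteq N$ and
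\[\big\langle(k_N(y_\zeta),E_\zeta\cap\delta):\zeta<\xi\big\rangle\in M_\delta.\]
\end{enumerate}
\end{definition}

\begin{proposition}\label{exists}
If $\lambda$ is strongly inaccessible, or if $\bV=\bL$, then there is a capturing sequence.
\end{proposition}

\begin{proof}
First let $\lambda$ be strongly inaccessible. Put $M_\delta=\cH((|\delta|+\aleph_0)^+)$ and fix Skolem functions for $\cH(\chi)$. Given $S$, define $E_\xi$ recursively. It consists of $0$ and all $\delta\in(\xi,\lambda)$ such that the hull of $\delta\cup\{\lambda\}\cup\{y_\zeta:\zeta\leq\xi\}$ meets $\lambda$ in $\delta$. For $\xi,\delta$ as in (b), let $N$ be the hull of $\delta\cup\{\lambda\}\cup\{y_\zeta:\zeta<\xi\}$. Then $N\cap\lambda=\delta$, $\xi\leq\delta$ and $|N|=|\delta|$, so the required sequence is in $M_\delta$.

Now assume $\bV=\bL$ and $\lambda=\mu^+$. Let $M_\delta=L_\eta$ for the least $\eta>\delta$ with $L_\eta\prec L_\lambda$. Given $S$, put $z=(\lambda,L_\chi,S)$, and let $\nu_\xi$ be the $\xi$th ordinal $\nu$ such that $z\in L_\nu\models{\rm ZFC}^-$. Let $H_{\xi,\delta}\prec L_{\nu_\xi}$ consist of the elements definable in $L_{\nu_\xi}$ from $z$ and ordinals below $\delta$. Define the clubs
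\[E_\xi=\{0\}\cup\{\delta\in(\xi,\lambda):H_{\xi,\delta}\cap\lambda=\delta\}.\]
By absoluteness and replacement, the sequence $\langle(\nu_\zeta,E_\zeta):\zeta<\xi\rangle$ belongs to $L_{\nu_\xi}$. Both this sequence and $y_\xi$ are defined there from $z$ by formulas which do not depend on $\xi$. Consequently, for $\zeta<\xi<\delta$,
\[H_{\zeta,\delta}\subseteq H_{\xi,\delta}\cap L_{\nu_\zeta}\prec L_{\nu_\zeta}.\]
In particular the clubs decrease.

Let $\xi,\delta$ be as in (b), so $\xi\leq\delta$. Put $H=\bigcup_{\zeta<\xi}H_{\zeta,\delta}$ and let $k$ be its collapsing map. Then $H\cap\lambda=\delta>\mu$, and $H\cap L_{\nu_\zeta}\prec L_{\nu_\zeta}$ for $\zeta<\xi$. The set $N=H\cap L_\chi$ is an elementary submodel of $L_\chi=\cH(\chi)$. It contains $\lambda$ and all $y_\zeta$ for $\zeta<\xi$, and $k_N=k\rest N$.

By condensation, $k$ maps $H\cap L_{\nu_\zeta}$ onto some $L_{\bar{\nu}_\zeta}$, in which $\delta=k(\lambda)$ is a cardinal. Some $L_\beta\in M_\delta$ contains a function from $\mu$ onto $\delta$, so all $\bar{\nu}_\zeta$ are below this $\beta$. By elementarity, $\bar{\nu}_\zeta$ is the $\zeta$th ordinal $\nu$ such that $k(z)\in L_\nu\models{\rm ZFC}^-$. Hence $k(z)$ and $\langle L_{\bar{\nu}_\zeta}:\zeta<\xi\rangle$ belong to $M_\delta$.

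Finally, $k(y_\zeta)$ is defined in $L_{\bar{\nu}_\zeta}$ from $k(z)$ by a fixed formula. The set $E_\zeta\cap\delta$ consists of $0$ and those $\gamma\in(\zeta,\delta)$ for which the definable hull of $\gamma\cup\{k(z)\}$ in $L_{\bar{\nu}_\zeta}$ meets $\delta$ in $\gamma$. So the sequence in (b) belongs to $M_\delta$.
\end{proof}

{\bf From now until Theorem \ref{kill} is proved, we assume that $\lambda^{<\lambda}=\lambda$, $2^\lambda=\lambda^+$, and that $\langle M_\delta:\delta<\lambda\rangle$ is a capturing sequence.}

A club $C$ is {\em captured\/} if $C\cap\delta\in M_\delta$ for all $\delta\in C$. Equivalently, $C\cap(\alpha+1)\in M_\alpha$ for all $\alpha<\lambda$. Hence a club which is a Boolean combination of captured clubs and intervals is captured. The clubs $E_\zeta$ in \ref{capt}(b) are captured too: take $\xi=\zeta+1$.

\begin{observation}\label{oneclub}
For every club $C$ and $x\in{}^\lambda 2$ there is a captured club $E\subseteq C$ such that $x\rest\delta\in M_\delta$ for all $\delta\in E$.
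\end{observation}

\begin{proof}
Apply \ref{capt}(b) to the function with constant value $(C,x)$, and take $E_0$.
\end{proof}

\section{Forcing with words}

Fix a sequence $\bar{x}=\langle x_i:i<\lambda^+\rangle$ of distinct members of ${}^\lambda 2$.

\begin{definition}
\begin{enumerate}
\item The {\em letters\/} are the members of ${}^{<\lambda}2$ and additional symbols $b_\beta$ for $\beta<\lambda$ (coded in an absolute way). Let $F$ be the free group on the letters, viewed as the set of reduced words. Let $F_\alpha$ be its subgroup generated by ${}^{\leq\alpha}2\cup\{b_\beta:\beta<\alpha\}$.
\item For $\delta\leq\alpha<\lambda$, a {\em $(\delta,\alpha)$--lift\/} is a homomorphism $\pi:F_\delta\longrightarrow F_\alpha$ which sends each $s\in{}^\delta 2$ to a member of ${}^{\leq\alpha}2$ extending $s$, and fixes the other generators of $F_\delta$. As a set, $\pi$ is identified with $\{(s,\pi(s)):s\in{}^\delta2,\ \pi(s)\neq s\}$.
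\end{enumerate}
\end{definition}

The only $(\delta,\delta)$--lift is the identity. A $(\delta,\gamma)$--lift followed by a $(\gamma,\alpha)$--lift is a $(\delta,\alpha)$--lift.

For a set of ordinals $w$, we write $\langle z_\iota:\iota\in w\rangle\in^* M_\delta$ if this system belongs to $M_\delta$ after it is re-indexed increasingly by the order type of $w$. A subset of $w$ is {\em $\delta$--visible in $w$\/} if its characteristic function is $\in^* M_\delta$. Visibility is transitive. The relation $\in^* M_\delta$ is preserved by restriction to a $\delta$--visible set, and by gluing finitely many systems given on $\delta$--visible pieces of $w$. When we say that an object is {\em computed\/} from others, we mean by a definition absolute for transitive models of ${\rm ZFC}^-$. Each $M_\delta$ is closed under such definitions.

We will add functions $c_\iota\in\prod_{\alpha<\lambda}F_\alpha$ for $\iota<\lambda^{++}$. A condition fixes an initial segment of $c_\iota$. On each later interval of its club, it prescribes how $c_\iota$ depends on its value at the left endpoint.

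\begin{definition}\label{forcing}
(1)\quad {\bf A condition in $\bbP$} is a tuple $p=(C,a,\tau,\bar{\pi},\bar{t})$ satisfying (P1)--(P4) below, where $w_\delta=\{\iota\in a:\tau(\iota)\leq\delta\}$.
\begin{enumerate}
\item[(P1)] $C$ is a captured club, $a\subseteq\lambda^{++}$ and $\tau:a\longrightarrow C\setminus(\acc(C)\cup\{0\})$. For $\delta\in C$ we have $\tau\rest w_\delta\in^* M_\delta$.
\item[(P2)] For $\delta\in C$, the system $\langle x_i\rest\delta:i\in w_\delta\cap\lambda^+\rangle$ is one-to-one and $\in^* M_\delta$.
\item[(P3)] $\bar{\pi}=\langle\pi_\alpha:\alpha<\lambda\rangle$, where $\pi_\alpha$ is an $(h_C(\alpha),\alpha)$--lift, equal to the identity if $h_C(\alpha)=0$. For all $\alpha<\lambda$ we have $\bar{\pi}\rest(\alpha+1)\in M_\alpha$.
\item[(P4)] $\bar{t}=\langle t_\iota:\iota\in a\rangle$, where $t_\iota\in\prod_{\alpha<\lambda}F_\alpha$. For $\delta\in C$ we have $t_\iota(\delta)=1$ for all $\iota\in w_\delta$, and $\langle t_\iota\rest\delta:\iota\in w_\delta\rangle\in^* M_\delta$.
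\end{enumerate}
We attach the superscript $p$ to these objects, and we put $h^p=h_{C^p}$ and
\[\ell^p_i(\alpha)=\pi^p_\alpha\big(x_i\rest h^p(\alpha)\big)\qquad\mbox{for }i\in a^p\cap\lambda^+,\ \alpha<\lambda.\]

\noindent(2)\quad The set $\pos(p)$ consists of all systems $\langle c_\iota:\iota\in a\rangle$ of members of $\prod_{\alpha<\lambda}F_\alpha$ such that
\begin{enumerate}
\item[$(*)_1$] $c_\iota(\alpha)=t_\iota(\alpha)$ for $\alpha<\tau(\iota)$, and $c_\iota(\alpha)=t_\iota(\alpha)\cdot\pi_\alpha\big(c_\iota(h_C(\alpha))\big)$ for $\alpha\geq\tau(\iota)$,
\item[$(*)_2$] $\langle c_\iota\rest(\delta+1):\iota\in w_\delta\rangle\in^* M_\delta$ for every $\delta\in C$.
\end{enumerate}

\noindent(3)\quad {\bf The order of $\bbP$} is given by: $p\leq q$ if and only if
\begin{enumerate}
\item[(O1)] $C^q\subseteq C^p$, $a^p\subseteq a^q$, $\tau^q(\iota)=\min(C^q\setminus\tau^p(\iota))$ for $\iota\in a^p$, and for $\delta\in C^q$ the set $w^p_\delta$ (which equals $w^q_\delta\cap a^p$) is $\delta$--visible in $w^q_\delta$,
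\item[(O2)] $\pi^q_\alpha=\pi^p_\alpha\circ\pi^q_{h^p(\alpha)}$ for all $\alpha<\lambda$,
\item[(O3)] $\ell^q_i(\alpha)=\ell^p_i(\alpha)$ for $i\in a^p\cap\lambda^+$ and $\alpha\geq\tau^q(i)$,
\item[(O4)] $\bar{t}^q\rest a^p\in\pos(p)$.
\end{enumerate}
\end{definition}

By (P1) we have $|w_\delta|<\lambda$ and $|a|\leq\lambda$, and $w_\delta=\bigcup_{\gamma<\delta}w_\gamma$ for $\delta\in\acc(C)$. Also $\bar{t}^p\in\pos(p)$, so $\leq$ is reflexive. The condition with $C=\lambda$ and $a=\emptyset$ is the weakest one.

\begin{lemma}
If $p\leq q$ and $\bar{c}\in\pos(q)$, then $\bar{c}\rest a^p\in\pos(p)$. The relation $\leq$ is transitive.
\end{lemma}

\begin{proof}
Let $\iota\in a^p$, $\alpha<\lambda$, $\gamma=h^p(\alpha)$ and $\delta=h^q(\alpha)=h^q(\gamma)$. If $\alpha<\tau^q(\iota)$, then $c_\iota$ agrees with $t^q_\iota$ on $\alpha+1$, and $(*)_1$ follows from (O4). Otherwise (O2) and (O4) give
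\[c_\iota(\alpha)=t^p_\iota(\alpha)\cdot\pi^p_\alpha(t^q_\iota(\gamma))\cdot\pi^p_\alpha\big(\pi^q_\gamma(c_\iota(\delta))\big)=t^p_\iota(\alpha)\cdot\pi^p_\alpha(c_\iota(\gamma)).\]

For $(*)_2$, let $\gamma\in C^p$ and $\delta=h^q(\gamma)$. By (P1), $w^p_\delta$ is $\gamma$--visible in $w^p_\gamma$. If $\iota\in w^p_\gamma\setminus w^p_\delta$, then $\tau^q(\iota)>\gamma$, so $c_\iota$ agrees with $t^q_\iota$ on $\gamma+1$. If $\iota\in w^p_\delta$, then $c_\iota\rest(\gamma+1)$ is computed from $c_\iota\rest(\delta+1)$, $t^q_\iota\rest(\gamma+1)$ and $\bar{\pi}^q\rest(\gamma+1)$. The corresponding systems are available in $M_\gamma$: the first by $(*)_2$ for $q$ and (O1), the second by (O4), and the third by (P3).

Now let $p\leq q\leq r$. We have just shown (O4) for $p,r$. Clauses (O1) and (O3) are clear. With $\alpha,\gamma,\delta$ as in the first paragraph,
$\pi^r_\alpha=\pi^q_\alpha\circ\pi^r_\delta=\pi^p_\alpha\circ\pi^q_\gamma\circ\pi^r_\delta=\pi^p_\alpha\circ\pi^r_\gamma$, which is (O2).
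\end{proof}

\begin{definition}
Let $p\in\bbP$ and let $C\subseteq C^p$ be a captured club. We define $q=p/C$ as follows. Put $C^q=C$, $a^q=a^p$, $\bar{t}^q=\bar{t}^p$, and define $\tau^q$ by (O1). For $\gamma\in C^p$ and $\delta=h_C(\gamma)$, let $\pi^q_\gamma$ be the $(\delta,\gamma)$--lift which sends $x_i\rest\delta$ to $x_i\rest\gamma$ for $i\in w^p_\delta\cap\lambda^+$ and moves no other letter. The remaining $\pi^q_\alpha$ are defined by (O2).
\end{definition}

The lifts are well defined by (P2). The sequence $\bar{\pi}^q\rest(\alpha+1)$ is computed from $\bar{\pi}^p\rest(\alpha+1)$, the two clubs up to $\alpha$, and the systems in (P1) and (P2) for $p$ at $h^p(\alpha)$. So it belongs to $M_\alpha$. The other demands are immediate, and thus $p\leq p/C\in\bbP$.

\begin{lemma}\label{dense}
For every $\iota<\lambda^{++}$ and every club $C$, the set of all $q\in\bbP$ with $\iota\in a^q$ and $C^q\subseteq C$ is open dense.
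\end{lemma}

\begin{proof}
Given $p$, use \ref{oneclub} to find a captured club $E\subseteq C\cap C^p$. If $\iota\in a^p$, take $p/E$. Suppose $\iota\notin a^p$. If $\iota<\lambda^+$, then for club many $\delta$ we have $\Delta(x_\iota,x_j)<\delta$ for all $j\in w^p_\delta\cap\lambda^+$. In this case choose $E$ so that all $\delta\in E$ have this property and satisfy $x_\iota\rest\delta\in M_\delta$. Now add $\iota$ to $p/E$, with $\tau(\iota)=\min(E\setminus\{0\})$ and $t_\iota$ constantly $1$.
\end{proof}

For a generic filter $G\subseteq\bbP$ and $\iota<\lambda^{++}$ let
\[c_\iota=\bigcup\{t^p_\iota\rest\tau^p(\iota):p\in G,\ \iota\in a^p\},\]
and let $\name{c}_\iota$ be its name. By (O4) and Lemma \ref{dense}, $c_\iota\in\prod_{\alpha<\lambda}F_\alpha$, and every condition $p$ forces that $\langle\name{c}_\iota:\iota\in a^p\rangle$ satisfies the equations $(*)_1$ for $p$.

\begin{proposition}\label{cc}
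$\bbP$ has size $\lambda^{++}$ and satisfies the $\lambda^{++}$--cc.
\end{proposition}

\begin{proof}
Up to an increasing renaming of $a^p$, there are at most $2^\lambda=\lambda^+$ conditions. Since $(\lambda^{++})^\lambda=\lambda^{++}$, the first assertion follows. By the $\Delta$--system lemma, among any $\lambda^{++}$ conditions we find two, $p$ and $q$, which differ by such a renaming only and satisfy $a^p=u\cup v$, $a^q=u\cup v'$. Here $u\cup\lambda^+$ lies below $v$, and $v$ lies below $v'$. Then $(C^p,a^p\cup a^q,\tau^p\cup\tau^q,\bar{\pi}^p,\bar{t}^p\cup\bar{t}^q)$ is a condition stronger than both. Indeed, each of its sets $w_\delta$ consists of three consecutive pieces, lying in $u$, $v$ and $v'$, and these pieces are $\delta$--visible.
\end{proof}

\section{Fusion without completeness}

\begin{definition}
Let $p\in\bbP$ and $\delta\in C^p$.
\begin{enumerate}
\item We write $p\leq_\delta q$ if $p\leq q$, $C^q\cap(\delta+1)=C^p\cap(\delta+1)$ and $w^q_\delta=w^p_\delta$.
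\item $\pos(p,\delta)$ is the set of all systems $\sigma=\langle\sigma_\iota:\iota\in w^p_\delta\rangle$ of members of $\prod_{\alpha\leq\delta}F_\alpha$ which satisfy $(*)_1$ at all $\alpha\leq\delta$ and $(*)_2$ at all points of $C^p\cap(\delta+1)$.
\item For $\sigma\in\pos(p,\delta)$, we obtain $p^\sigma$ from $p/(C^p\setminus(0,\delta])$ by redefining, for $\iota\in w^p_\delta$,
\[t_\iota(\alpha)=\begin{cases}\sigma_\iota(\alpha)&\mbox{if }\alpha<\delta,\\ t^p_\iota(\alpha)\cdot\pi^p_\alpha(\sigma_\iota(\delta))&\mbox{if }h^p(\alpha)=\delta.\end{cases}\]
\end{enumerate}
\end{definition}

\begin{observation}\label{hist}
Let $p\in\bbP$ and $\delta\in C^p$.
\begin{enumerate}
\item $0<|\pos(p,\delta)|<\lambda$, and $p\leq p^\sigma\in\bbP$ for $\sigma\in\pos(p,\delta)$.
\item If $q\geq p$ and $C^q\cap(\delta+1)=\{0\}$, then $q\geq p^\sigma$ for $\sigma=\langle t^q_\iota\rest(\delta+1):\iota\in w^p_\delta\rangle$. Hence $\{p^\sigma:\sigma\in\pos(p,\delta)\}$ is predense above $p$.
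\item If $p\leq_\delta q$, then $p$ and $q$ have the same $\tau\rest w_\delta$, $\bar{\pi}\rest(\delta+1)$ and $\langle t_\iota\rest\delta:\iota\in w_\delta\rangle$. Moreover $\pos(q,\delta)=\pos(p,\delta)$, and $p^\sigma\leq q^\sigma$ for each $\sigma$ in this set.
\end{enumerate}
\end{observation}

\begin{proof}
(1)\quad Each $\sigma$ is $\in^* M_\delta$, and $\bar{t}^p$ supplies one. The changes made in $p^\sigma$ respect $(*)_1$, and for $\gamma\in C^p\setminus(\delta+1)$ they are computed in $M_\gamma$.

(2)\quad At ordinals $\alpha$ with $h^p(\alpha)>\delta$, the demands for $q\geq p^\sigma$ are those for $q\geq p$. At the other $\alpha$, the lifts of $q$ and $p^\sigma$ are identities, and $\bar{t}^q\rest a^p$ agrees with $\bar{t}^{p^\sigma}$ by $(*)_1$.

(3)\quad Use (O1), (O2) and (O4), noting that $\pi^q_\gamma$ is the identity and $t^q_\iota(\gamma)=1$ for $\gamma\in C^p\cap(\delta+1)$, $\iota\in w^p_\gamma$. For the last assertion apply (2) to $q^\sigma$.
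\end{proof}

The next lemma is the reason for using a group rather than a semigroup of words.

\begin{lemma}\label{amal}
If $\sigma\in\pos(p,\delta)$ and $r\geq p^\sigma$, then there is $q\geq_\delta p$ with $q^\sigma=r$.
\end{lemma}

\begin{proof}
Let $\delta'=\min(C^r\setminus\{0\})$, so $\delta'>\delta$. Put $C^q=(C^p\cap(\delta+1))\cup C^r$ and $a^q=a^r$. Let $\tau^q$ agree with $\tau^p$ on $w^p_\delta$ and with $\tau^r$ elsewhere. Take $\pi^q_\alpha$ from $p/C^q$ if $\alpha<\delta'$, and from $r$ otherwise. Let $\bar{t}^q$ agree with $\bar{t}^r$, except that for $\iota\in w^p_\delta$
\[t^q_\iota(\alpha)=\begin{cases}t^p_\iota(\alpha)&\mbox{if }\alpha<\delta,\\ t^r_\iota(\alpha)\cdot\pi^q_\alpha(\sigma_\iota(\delta))^{-1}&\mbox{if }\delta\leq\alpha<\delta'.\end{cases}\]
For these $\iota$ we have $t^r_\iota\rest(\delta+1)=\sigma_\iota$, and so $t^q_\iota(\delta)=1$.

Consider the demands of the form $\in^* M_\gamma$ in (P1), (P2), (P4), (O1) and (O4) for $p,q$. For $\gamma\leq\delta$ they concern systems of $p$. For $\gamma>\delta$ they concern the systems occurring in the same demands for $p,r$, changed on the $\gamma$--visible set $w^p_\delta$. The changes are computed from $\sigma$, the systems of $p$ at $\delta$, and $\bar{\pi}^q\rest(\gamma+1)$. So these demands hold, and $q\in\bbP$.

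Clauses (O2) and (O3) are inherited from $p/C^q$ below $\delta'$, and from $r$ elsewhere. The only new instances of $(*)_1$ in (O4) have $\iota\in w^p_\delta$ and $\delta\leq\alpha<\delta'$. For them, with $\gamma=h^p(\alpha)$,
\[t^q_\iota(\alpha)=t^p_\iota(\alpha)\cdot\pi^p_\alpha(t^r_\iota(\gamma))\cdot\pi^p_\alpha\big(\pi^q_\gamma(\sigma_\iota(\delta))\big)^{-1}=t^p_\iota(\alpha)\cdot\pi^p_\alpha(t^q_\iota(\gamma)).\]
Thus $p\leq_\delta q$. Passing from $q$ to $q^\sigma$ undoes all changes made to $r$.
\end{proof}

Let $\xi\leq\lambda$ be a limit ordinal. Suppose that $\langle p_\zeta:\zeta<\xi\rangle$ is increasing in $\bbP$ and that $C=\bigcap_{\zeta<\xi}C^{p_\zeta}$ is a club. For each $\alpha<\lambda$, the ordinals $h^{p_\zeta}(\alpha)$ do not increase with $\zeta$. So they equal $\delta=h_C(\alpha)$ from some $\zeta(\alpha)<\xi$ on. By (O2), (O4) and (P4),
\begin{enumerate}
\item[$(\odot)$] if $\zeta(\alpha)\leq\zeta\leq\zeta'<\xi$, $\delta\leq\beta\leq\alpha$ and $\iota\in a^{p_\zeta}$, then $\pi^{p_{\zeta'}}_\beta=\pi^{p_\zeta}_\beta$ and $t^{p_{\zeta'}}_\iota(\beta)=t^{p_\zeta}_\iota(\beta)$.
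\end{enumerate}
We define the {\em limit\/} of the sequence as $(C,a,\tau,\bar{\pi},\bar{t})$, where $a=\bigcup_{\zeta<\xi}a^{p_\zeta}$, $\tau(\iota)=\min(C\setminus\tau^{p_\zeta}(\iota))$ for any $\zeta$ with $\iota\in a^{p_\zeta}$, and $\pi_\alpha$, $t_\iota(\alpha)$ are the eventual values. For $\delta\in C$ we then have $w_\delta=\bigcup_{\zeta<\xi}w^{p_\zeta}_\delta$.

\begin{lemma}\label{limit}
The limit is a condition stronger than all $p_\zeta$, provided that for every $\delta\in C$:
\begin{enumerate}
\item[$(\oplus)_\delta$] $C\cap\delta$ and $\bar{\pi}\rest\delta$ belong to $M_\delta$, the systems listed in {\rm (P1)}, {\rm (P2)} and {\rm (P4)} at $\delta$ are $\in^* M_\delta$, and each $w^{p_\zeta}_\delta$ is $\delta$--visible in $w_\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The values of $\tau$ avoid $\acc(C)\cup\{0\}$. Each equation or inequality demanded in (P2)--(P4) and (O2)--(O4) involves finitely many eventual values, so it is inherited from a sufficiently late term. Two demands remain.

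First, let $\alpha<\lambda$ and $\delta=h_C(\alpha)$. Then $\bar{\pi}\rest(\alpha+1)\in M_\alpha$, because $\bar{\pi}\rest\delta\in M_\delta$ and on $[\delta,\alpha]$ the lifts are those of $p_{\zeta(\alpha)}$.

Second, we need $(*)_2$ for $\bar{t}\rest a^{p_\zeta}$ at each $\gamma\in C^{p_\zeta}$. Let $\delta=h_C(\gamma)$, and let $r=p_{\zeta'}$ for some $\zeta'\geq\zeta,\zeta(\gamma)$. If $\iota\in w^{p_\zeta}_\gamma\setminus w^{p_\zeta}_\delta$, then $\tau^r(\iota)>\gamma$, so $t_\iota$ and $t^r_\iota$ agree on $\gamma+1$. If $\iota\in w^{p_\zeta}_\delta$, then they agree on $[\delta,\gamma]$ by $(\odot)$. Finally $\langle t_\iota\rest\delta:\iota\in w^{p_\zeta}_\delta\rangle\in^* M_\delta$ by $(\oplus)_\delta$. So the demand follows from (O4) for $p_\zeta\leq r$.
\end{proof}

\begin{definition}
For $p\in\bbP$, the game $\Game(p)$ between COM and INC lasts $\lambda$ steps. Put $p_0=p$. At stage $\xi<\lambda$:
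\begin{itemize}
\item INC chooses $\delta_\xi\in C^{p_\xi}$, with $\delta_\xi\geq\delta_\zeta$ for all $\zeta<\xi$, and a condition $r_\xi\geq_{\delta_\xi}p_\xi$,
\item COM answers with a condition $p_{\xi+1}\geq_{\delta_\xi}r_\xi$.
\end{itemize}
For limit $\xi<\lambda$ we let $p_\xi$ be the limit of $\langle p_\zeta:\zeta<\xi\rangle$. We do the same for $\xi=\lambda$ if the ordinals $\delta_\zeta$ are unbounded in $\lambda$. COM wins if each of these limits is a condition stronger than the earlier ones.
\end{definition}

As long as COM has not lost, we have $p_\zeta\leq_{\delta_\zeta}r_\zeta\leq_{\delta_\zeta}p_\xi$ for $\zeta<\xi$. In particular, all $\delta_\zeta$ stay in the clubs, so the intersection needed at $\xi=\lambda$ is a club.

\begin{theorem}\label{game}
INC has no winning strategy in $\Game(p)$.
\end{theorem}

\begin{proof}
Fix a strategy of INC. Given clubs $\langle E_\zeta:\zeta<\xi\rangle$, try to run the play in which INC follows it and COM answers with
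\[p_{\zeta+1}=r_\zeta\big/\big(C^{r_\zeta}\cap((\delta_\zeta+1)\cup E_\zeta)\big).\]
If this gives a legal play reaching the move $r_\xi$, let $S(\langle E_\zeta:\zeta<\xi\rangle)=(r_\xi,\bar{x})$. Otherwise let this value be $\emptyset$. Take $\bar{E}$ for $S$ as in \ref{capt}(b). Its clubs are captured, so COM's answers are legal. We show that she wins.

Suppose that the play has reached a stage $\xi\leq\lambda$ at which a limit is to be taken. This limit $(C,a,\tau,\bar{\pi},\bar{t})$ is also the limit of $\langle r_\zeta:\zeta<\xi\rangle$. Let $\delta\in C$. We verify $(\oplus)_\delta$.
\smallskip

\noindent{\sc Case 1:}\quad $\delta\leq\delta_\zeta$ for some $\zeta<\xi$.\\
Then all later conditions are $\geq_\delta p_\zeta$. By \ref{hist}(3), the objects in $(\oplus)_\delta$ are those of $p_\zeta$, so $(\oplus)_\delta$ holds.
\smallskip

\noindent{\sc Case 2:}\quad $\delta>\delta_\zeta$ for all $\zeta<\xi$.\\
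Then $\xi<\lambda$ and $0<\delta\in\bigcap_{\zeta<\xi}E_\zeta$. Take $N$ as in \ref{capt}(b) and put $k=k_N$. Since $N\cap\lambda=\delta$, every member of $N$ of size ${<}\lambda$ is included in $N$. So $k$ is the identity on $N\cap\cH(\lambda)$, and $k(f)=f\rest\delta$ for every $f:\lambda\longrightarrow\cH(\lambda)$ in $N$.

Let $\zeta<\xi$. As $r_\zeta\in N$, we have $\delta\in\acc(C^{r_\zeta})$, and therefore $w^{r_\zeta}_\delta=\bigcup_{\gamma<\delta}w^{r_\zeta}_\gamma=a^{r_\zeta}\cap N$. Thus $k(r_\zeta)$ is
\[\big(C^{r_\zeta}\cap\delta,\ w^{r_\zeta}_\delta,\ \tau^{r_\zeta}\rest w^{r_\zeta}_\delta,\ \bar{\pi}^{r_\zeta}\rest\delta,\ \langle t^{r_\zeta}_\iota\rest\delta:\iota\in w^{r_\zeta}_\delta\rangle\big)\]
with each index $\iota$ renamed as $k(\iota)$. Likewise $k(\bar{x})$ is $\langle x_i\rest\delta:i\in N\cap\lambda^+\rangle$ renamed. The renaming is increasing and does not depend on $\zeta$. The model $M_\delta$ contains $k(\bar{x})$ and the whole sequence $\langle k(r_\zeta):\zeta<\xi\rangle$. Applying the definition of the limit to this sequence, with $\delta$ added to the clubs, we compute in $M_\delta$ all objects listed in $(\oplus)_\delta$.
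\end{proof}

\begin{theorem}\label{preserve}
The forcing notion $\bbP$ adds no sequences of ordinals of length ${<}\lambda$, preserves cofinalities and forces $2^\lambda=\lambda^{++}$. Every club of $\lambda$ in $\bV^{\bbP}$ contains a club from $\bV$.
\end{theorem}

\begin{proof}
Given fewer than $\lambda$ open dense sets, let INC always play $\delta_\xi=0$ and enter these sets one by one. By Theorem \ref{game}, their intersection is dense. This gives the first assertion.

Now let $p$ force that $\name{f}$ is a function from $\lambda$ to the ordinals. We claim that
\begin{enumerate}
\item[$(\boxplus)$] there are $q\geq p$ and $\delta^\nu\in C^q$ (for $\nu<\lambda$) such that $q^\sigma$ decides $\name{f}(\nu)$ for every $\sigma\in\pos(q,\delta^\nu)$.
\end{enumerate}
Let INC play $\Game(p)$ in $\lambda$ rounds. If round $\nu$ starts at stage $\xi$, he picks $\delta^\nu\in C^{p_\xi}$ above $\nu$ and above all earlier $\delta_\zeta$. He then spends one stage on each $\sigma\in\pos(p_\xi,\delta^\nu)$. At such a stage $\zeta$ he plays $\delta_\zeta=\delta^\nu$ and, using Lemma \ref{amal}, a condition $r_\zeta\geq_{\delta^\nu}p_\zeta$ such that $(r_\zeta)^\sigma$ decides $\name{f}(\nu)$. Every round has length ${<}\lambda$, so the rounds fill exactly $\lambda$ stages. Some play by this strategy is won by COM. By \ref{hist}(3), its final limit $q=p_\lambda$ satisfies $(\boxplus)$.

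By \ref{hist}(1,2), $q$ leaves fewer than $\lambda$ possibilities for each $\name{f}(\nu)$. Hence $\lambda^+$ stays regular. Also, every new function from $\lambda$ to $\lambda$ is dominated by an old one, so every new club contains an old one. Larger cofinalities are preserved by \ref{cc}.

By $(\boxplus)$, every subset of $\lambda$ in the extension has a name built from $\lambda$ conditions. So $2^\lambda\leq\lambda^{++}$ there. Finally, the functions $c_\iota$ are distinct. Indeed, if $\iota\neq\iota'$ are in $w^p_\delta$, then some $\sigma\in\pos(p,\delta)$ has $\sigma_\iota(\delta)=b_0$ and $\sigma_{\iota'}(\delta)=1$.
\end{proof}

\section{Having the last word}

We say that a letter $s$ {\em occurs\/} at a place of a reduced word if $s$ or $s^{-1}$ stands there.

\begin{definition}
Let $u\in F$ and $s\in{}^{<\lambda}2$. If $s$ does not occur in $u$, let $\sep(u,s)$ be the length of $s$. Otherwise let $\sep(u,s)$ be the maximum of $\Delta(s,s')+1$ over all $s'\in{}^{<\lambda}2$ which occur in $u$ to the right of the last occurrence of $s$. (The maximum of the empty set is $0$.)

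Also, let $e(u,s)=0$ if $u$ ends with $s^{-1}$, and $e(u,s)=1$ otherwise.
\end{definition}

\begin{lemma}\label{words}
Let $u\in F$.
\begin{enumerate}
\item If $s,s'\in{}^{<\lambda}2$ are incomparable, then $\max(\sep(u,s),\sep(u,s'))>\Delta(s,s')$.
\item Let $\pi$ be a $(\delta,\alpha)$--lift, $s\in{}^\delta 2$ and $\ell=\pi(s)$. Then
\[\sep\big(u\cdot\ell^{\,e(u,\ell)}\cdot b_\delta\cdot\pi(v),\ \ell\big)\leq\delta\quad\mbox{ for every }v\in F_\delta.\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1)\quad Both sequences are longer than $\Delta(s,s')$, so we may assume that both occur in $u$. Then one of them occurs to the right of the last occurrence of the other.

(2)\quad The reduced word $u\cdot\ell^{\,e(u,\ell)}$ ends with $\ell$ or $\ell^{-1}$, and $b_\delta$ does not occur in $\pi(v)$. So there is no cancellation on either side of $b_\delta$. Hence any sequence occurring to the right of the last occurrence of $\ell$ has the form $\pi(s')$ with $s'\in{}^{\leq\delta}2$, $s'\neq s$. Such a sequence is either shorter than $\delta$ or differs from $\ell$ below $\delta$. In both cases $\Delta(\ell,\pi(s'))<\delta$.
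\end{proof}

The point of (2) is that one of just {\em two\/} corrections works, whatever $u$ is. An ultrafilter has to choose one of them.

\begin{theorem}\label{kill}
$\bbP$ forces that there is no weakly reasonable P--point on $\lambda$.
\end{theorem}

\begin{proof}
Suppose that $p^*$ forces $\name{D}$ to be a weakly reasonable P--point. For each $A\subseteq\lambda$ in $\bV$, fix a maximal antichain ${\mathcal I}_A$ of conditions deciding ``$A\in\name{D}$''. By $2^\lambda=\lambda^+$ and \ref{cc}, these antichains contain at most $\lambda^+$ conditions altogether. Fix $\iota\in[\lambda^+,\lambda^{++})$ which is not in $a^r$ for any of these conditions $r$.

Let $G$ be generic with $p^*\in G$, and put $D=\name{D}^G$. For $i<\lambda^+$ choose $p_i\in G$ with $i\in a^{p_i}$, and define
\[\varphi_i(\alpha)=\sep\big(c_\iota(\alpha),\ell^{p_i}_i(\alpha)\big).\]
The sequence $\ell^{p_i}_i(\alpha)$ extends $x_i\rest h^{p_i}(\alpha)$. So for $i\neq j$, Lemma \ref{words}(1) gives $\max(\varphi_i(\alpha),\varphi_j(\alpha))>\Delta(x_i,x_j)$ for all large $\alpha$. By Theorem \ref{preserve}, Lemma \ref{separ} applies in $\bV[G]$. Fix $i$ such that $\varphi_i$ is bounded on no set from $D$.

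As $D$ is a P--point, $\{\varphi_i\geq h_C\}\in D$ for some club $C$, which we may take from $\bV$. By \ref{dense} and (O3) there is $p\in G$, stronger than $p^*$ and $p_i$, such that $\iota\in a^p$, $C^p\subseteq C$ and
\begin{enumerate}
\item[$(\circledast)_1$] $p\Vdash$ `` $\big\{\alpha<\lambda:\sep\big(\name{c}_\iota(\alpha),\ell^p_i(\alpha)\big)\geq h^p(\alpha)\big\}\in\name{D}$ ''.
\end{enumerate}
As $D$ is weakly reasonable, there are $e^*\in\{0,1\}$ and a club $C'\subseteq C^p$, again from $\bV$, such that
\[A=\big\{\alpha<\lambda:h_{C'}(\alpha)<h^p(\alpha)\ \mbox{ and }\ e\big(t^p_\iota(\alpha),\ell^p_i(\alpha)\big)=e^*\big\}\in D.\]
The set $A$ is in $\bV$. Let $r\in G\cap{\mathcal I}_A$, so
\begin{enumerate}
\item[$(\circledast)_2$] $r\Vdash$ `` $A\in\name{D}$ ''.
\end{enumerate}
Take $q\geq p,r$ such that $C^q\subseteq C'$ and $\delta_0=\min(C^q\setminus\{0\})$ is above $\tau^p(i)$ and $\tau^p(\iota)$. Then $\tau^q(i)=\tau^q(\iota)=\delta_0$.

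We return to $\bV$. Let $q'$ be obtained from $q$ by replacing $t^q_\iota$ with
\[t'(\alpha)=\begin{cases}t^p_\iota(\alpha)\cdot\ell^p_i(\alpha)^{e^*}\cdot b_{h^q(\alpha)}&\mbox{if }0<h^q(\alpha)<h^p(\alpha),\\ t^p_\iota(\alpha)&\mbox{otherwise.}\end{cases}\]
We claim that $q'$ is a condition stronger than both $p$ and $r$.

Clearly $t'(\alpha)\in F_\alpha$, and $t'(\delta)=1$ for non-zero $\delta\in C^q$. Let $\gamma\in C^p\setminus\tau^p(\iota)$. If $\gamma<\delta_0$, then $t'$ agrees with $t^p_\iota$ on $\gamma+1$. Otherwise $t'\rest(\gamma+1)$ is computed from $t^p_\iota\rest\gamma$, $x_i\rest\gamma$, $\bar{\pi}^p\rest(\gamma+1)$, $C^p\cap(\gamma+1)$ and $C^q\cap(\gamma+1)$. In both cases $t'\rest(\gamma+1)\in M_\gamma$. Changing a single entry to a member of $M_\gamma$ preserves $\in^* M_\gamma$. Hence $q'\in\bbP$, and $\bar{t}^{q'}\rest a^p$ satisfies $(*)_2$ for $p$.

Next we check $(*)_1$ for $p$ and $t'$. Below $\tau^p(\iota)$ we have $t'=t^p_\iota$. Let $\alpha\geq\tau^p(\iota)$ and $\gamma=h^p(\alpha)$. The same case of the definition of $t'$ applies to $\alpha$ and to $\gamma$. In the first case $t'(\gamma)=(x_i\rest\gamma)^{e^*}\cdot b_{h^q(\alpha)}$, and in the second case $t'(\gamma)=1$. Either way $t'(\alpha)=t^p_\iota(\alpha)\cdot\pi^p_\alpha(t'(\gamma))$. Clauses (O1)--(O3) do not mention $\bar{t}$, so $q'\geq p$. Finally $q'\geq r$, because $q\geq r$ and $\iota\notin a^r$. This proves the claim.

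Let $\alpha\in A\setminus\delta_0$, and put $\delta=h^q(\alpha)$ and $\ell=\ell^p_i(\alpha)$. Then $0<\delta\leq h_{C'}(\alpha)<h^p(\alpha)$, and $\ell=\pi^q_\alpha(x_i\rest\delta)$ by (O3). The condition $q'$ forces
\[\name{c}_\iota(\alpha)=t^p_\iota(\alpha)\cdot\ell^{\,e^*}\cdot b_\delta\cdot\pi^q_\alpha\big(\name{c}_\iota(\delta)\big).\]
Since $e^*=e(t^p_\iota(\alpha),\ell)$, Lemma \ref{words}(2) shows that $q'$ forces $\sep(\name{c}_\iota(\alpha),\ell)\leq\delta<h^p(\alpha)$. Thus $q'$ forces that the two members of $\name{D}$ named in $(\circledast)_1$ and $(\circledast)_2$ have bounded intersection. This contradicts the uniformity of $\name{D}$.
\end{proof}

The P--points which are not weakly reasonable are excluded by the following known result.

\begin{theorem}[Ketonen \cite{Ke76}; Donder, Jensen and Koppelberg \cite{DJK}]\label{sharp}
If a regular uncountable cardinal $\lambda=\lambda^{<\lambda}$ carries a weakly normal uniform ultrafilter, then $0^\#$ exists.
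\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
In $\bL$ we have GCH and, by \ref{exists}, a capturing sequence. Force with $\bbP$. The preservation properties and $2^\lambda=\lambda^{++}$ are given by \ref{preserve}. By \ref{kill}, no P--point on $\lambda$ in the extension is weakly reasonable. The extension satisfies $\lambda^{<\lambda}=\lambda$, and $0^\#$ does not exist in a set generic extension of $\bL$. So by \ref{compare}(2) and \ref{sharp} there are no other P--points on $\lambda$ either. The last assertion follows from \ref{robust}(1).
\end{proof}

\begin{remark}
For $\lambda=\omega_1$, Theorem \ref{sharp} can be avoided. For each limit $\delta<\omega_1$, list ${}^\delta2\cap M_\delta$ in order type $\omega$. If $x_i\rest\delta$ is on the list, let $\psi_i(\delta)$ be the maximum of $\Delta(s,x_i\rest\delta)+1$ over the finitely many $s$ listed before it. Put $\psi_i(\delta)=0$ in all other cases. The functions $\psi_i$ are regressive, and by \ref{oneclub} we have $\max(\psi_i,\psi_j)>\Delta(x_i,x_j)$ on a closed unbounded set whenever $i\neq j$. A weakly normal ultrafilter contains all such sets, so it would contradict Lemma \ref{separ}.
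\end{remark}

\begin{corollary}
In the models of Theorem \ref{main}, every uniform ultrafilter on $\lambda$ has a uniform ultrafilter on $\lambda$ strictly below it in the Rudin--Keisler order.
\end{corollary}

\begin{proof}
Let $f$ witness that $D$ is not a P--point. The image of $D$ under $f$ is uniform. It is not isomorphic to $D$, because $f$ is not one-to-one on any set from $D$ (see \cite{CN74}).
\end{proof}

\begin{corollary}
If ZFC is consistent, then each of the statements ``there is a P--point on $\omega_1$'' and ``there is a uniformly selective ultrafilter on $\omega_1$'' is independent of ${\rm ZFC}+{\rm CH}$, and also of ${\rm ZFC}+{\rm MA}+\neg{\rm CH}$.
\end{corollary}

\begin{proof}
Both statements follow from $2^{\aleph_1}=\aleph_2$, which is consistent with either theory. Both fail in the model of Theorem \ref{main} for $\lambda=\omega_1$, where CH holds. They still fail after ${\rm MA}+\neg{\rm CH}$ is forced over that model by a ccc forcing.
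\end{proof}

By \ref{compare}(1), these models contain no very reasonable ultrafilters on $\lambda$. So the first question in the closing problem of \cite{RS890} has a positive answer, and the non-existence result of that paper does not require inaccessibility. If $\lambda$ is strongly inaccessible, then Theorem \ref{kill} applies over any ground model with $2^\lambda=\lambda^+$.

\begin{problem}
\begin{enumerate}
\item Is it consistent that there are no P--points on $\omega_1$ and none on $\omega_2$? That no regular cardinal carries a P--point?
\item Is it consistent that, up to isomorphism, there is exactly one uniformly selective ultrafilter on $\omega_1$?
\end{enumerate}
\end{problem}

\end{document}
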